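\documentclass{amsart}
\usepackage{amssymb,amsthm}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\fe}{\mathfrak e}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fa}{\mathfrak a}
\newcommand{\sfl}{\mathsf l}
\newcommand{\sfn}{\mathsf n}
\newcommand{\sff}{\mathsf f}
\newcommand{\sfu}{\mathsf u}
\newcommand{\sfw}{\mathsf w}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\eone}{\mathbf e_1}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Src}{Src}
\DeclareMathOperator{\dist}{dist}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
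\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title[Soliton resolution for water waves]{Soliton resolution for non-breaking gravity water waves of small energy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study two-dimensional gravity water waves of finite depth and small energy, for as long as the curvature of the surface and the velocity gradient do not become large. We prove that the eigenvalues of the KdV Lax operator are almost conserved, with an error that is uniform in time. A global solution of this kind resolves into exact solitary waves ahead of a ray barely faster than the linear waves, and the sizes of these solitary waves are predicted by the eigenvalues of the initial data. The shape of the data is arbitrary. As a corollary, the manifold of KdV multisolitons is conditionally orbitally stable under the Euler flow, through all collisions.
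\end{abstract}

\maketitle

\section{Introduction}

Solitary waves were seen on water long before any equation was known to support them. Consider a two-dimensional irrotational flow over a flat bed, with depth and gravity normalized to one. The fluid occupies $\Omega_t=\{0<y<h(t,x)\}$, where $h=1+\eta$, and
\begin{equation}\label{WW}\tag{WW}
\begin{gathered}
u_t+u\cdot\nabla u+\nabla p=0,\qquad \operatorname{div}u=\operatorname{curl}u=0\quad\text{in }\Omega_t,\\
u_2=0\ \text{ at }y=0,\qquad \eta_t+u_1\eta_x=u_2\ \text{ and }\ p=\eta\ \text{ at }y=h.
\end{gathered}
\end{equation}
Here $p$ is the pressure less its hydrostatic part. Our solutions are classical: $\eta\in C^1_tH^3(\R)$, while $u$ and $p$ are restrictions of functions in $C^1_tH^3(\R^2)$. The local theory \cite{Lannes} provides such solutions for smooth data. They conserve
\[
E=\tfrac12\int\eta^2\,dx+\tfrac12\iint_{\Omega_t}|u|^2\,dx\,dy .
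\]

Scott Russell found that a heap of water of arbitrary shape sorts itself into solitary waves, followed by an oscillating tail. The accepted explanation runs as follows. For waves of length $\mu^{-1}$ and height $\mu^2$, the function
\begin{equation}\label{q def}
q=-\tfrac34\mu^{-2}(\eta+m),\qquad m=\int_0^hu_1\,dy,
\end{equation}
of the variables $X=\mu(x-t)$ and $\tau=\frac16\mu^3t$ approximately solves
\begin{equation}\label{KdV}\tag{KdV}
q_\tau=-q'''+6qq'.
\end{equation}
Inverse scattering then predicts one soliton $Q_\beta=-2\beta^2\sech^2(\beta\,\cdot)$ for each eigenvalue $-\beta^2$ of $-\partial_X^2+q$. In the original variables, the relevant operator is
\[
-\partial_x^2-\tfrac34\bigl(\eta(t,x)+m(t,x)\bigr).
\]
We write its negative eigenvalues as $-\kappa_1(t)^2<-\kappa_2(t)^2<\cdots$ with $\kappa_j>0$, and set $\kappa_j=0$ once they are exhausted. The prediction agrees well with experiment \cite{HS}.

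This explanation interchanges two limits. The approximation by \eqref{KdV} concerns times of order $\mu^{-3}$, whereas resolution concerns $t\to\infty$. Over longer times, the neglected terms could conceivably destroy solitons or build new ones out of radiation. We will show that this does not happen unless the wave first develops very large curvature or shear.

\begin{definition}[Tame solutions]
A solution of \eqref{WW} on a time interval $I$ is \emph{$\mu$-tame} if
\[
E\le\mu^3\quad\text{and}\quad \|\eta_{xx}(t)\|_{L^\infty}+\|\nabla u(t)\|_{L^\infty(\Omega_t)}\le\mu^{-1/3}\quad\text{for all }t\in I.
\]
\end{definition}

The second bound is a large one: on the long waves described above, its left side is of order $\mu^3$. Any solution for which that side never exceeds $M$, and for which $E\le M^{-9}$, is tame with $\mu=E^{1/3}$.

For small $\kappa>0$, the system \eqref{WW} has an exact solitary wave $W_\kappa=(\eta_\kappa,u_\kappa)$ with $\eta_\kappa\approx\frac43\kappa^2\sech^2(\kappa x)$ and speed $c_\kappa=(\frac{\tan2\kappa}{2\kappa})^{1/2}$; see \cite{FH}. We extend $u_\kappa$ above the surface as in Lemma~\ref{L:SW}.

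\begin{theorem}[Soliton resolution]\label{T:res}
For every $\eps>0$ there is $\mu_0>0$ with the following property. If $\mu\le\mu_0$ and $(\eta,u)$ is $\mu$-tame on $[0,\infty)$, then there are $N\ge0$, parameters $\kappa_1^+,\dots,\kappa_N^+>0$, positions $\xi_j(t)$, and a speed $1<c_*<1+\eps\mu^2$ such that
\[
\int_{c_*t}^\infty\Bigl[\Bigl|\eta-\sum_{j=1}^N\eta_{\kappa_j^+}(x-\xi_j(t))\Bigr|^2+\int_0^h\Bigl|u-\sum_{j=1}^Nu_{\kappa_j^+}(x-\xi_j(t),y)\Bigr|^2dy\Bigr]dx\longrightarrow0
\]
as $t\to\infty$. Moreover, $\xi_j(t)/t\to c_{\kappa_j^+}>c_*$, $|\xi_j-\xi_k|\to\infty$ for $j\ne k$, and
\[
|\kappa_j^+-\kappa_j(0)|\le\eps\mu\quad\text{for }j\le N,\qquad \kappa_{N+1}(0)\le\eps\mu .
\]
\end{theorem}

The data need not be long, unidirectional, localized, or close to any special solution. Reflections in $x$ and $t$ give the corresponding statements for left-going waves and negative times. The theorem rests on the following result, which does not presuppose a global solution.

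\begin{theorem}[Almost conservation of the spectrum]\label{T:spec}
For every $\eps>0$ there is $\mu_0>0$ such that for $\mu\le\mu_0$, every $\mu$-tame solution, on an interval $I$ of any length, satisfies
\[
|\kappa_j(t)-\kappa_j(t')|\le\eps\mu\quad\text{for all }t,t'\in I\text{ and all }j\ge1.
\]
\end{theorem}

Killip and Vi\c{s}an \cite{KV} proved that the multisolitons
\[
Q_{\vec b,\vec c}(X)=-2\partial_X^2\ln\det\Bigl[\delta_{jk}+\tfrac1{b_j+b_k}e^{-b_j(X-c_j)-b_k(X-c_k)}\Bigr]
\]
are orbitally stable under \eqref{KdV}, uniformly in $\vec c$, by using the eigenvalues as constraints in a variational problem. Theorem~\ref{T:spec} makes these constraints available for \eqref{WW}. Put $\tilde\eta_{\vec c}(x)=-\frac23\mu^2Q_{\vec b,\vec c}(\mu x)$ and
\[
\dist(t)^2=\inf_{\vec c\in\R^N}\mu^{-3}\int\Bigl[|\eta-\tilde\eta_{\vec c}|^2+\int_0^h|u-\tilde\eta_{\vec c}\,\eone|^2\,dy\Bigr]dx .
\]

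\begin{corollary}\label{C:orb}
Fix distinct $b_1,\dots,b_N>0$, normalized by scaling so that $\sum b_j^3\le\frac13$. For every $\eps>0$ there is $\delta>0$ such that if $\mu<\delta$, every $\mu$-tame solution on an interval $I\ni0$ with $\dist(0)<\delta$ satisfies $\sup_{t\in I}\dist(t)<\eps$.
\end{corollary}

These results have two limitations. First, they are conditional on tameness. Global regularity for \eqref{WW} is not known even for small data, and we do not address it. Second, Theorem~\ref{T:res} does not describe the region $|x|<c_*t$. That region contains the radiation and any solitary waves with $\kappa\ll\mu$.

Let us compare this with earlier work. The KdV approximation was justified for $t=O(\mu^{-3})$ and smooth long-wave data by Craig \cite{Craig} and by Schneider and Wayne \cite{SW}; see also \cite{AL}. With strong surface tension, solitary waves are constrained minimizers. Mielke \cite{Mielke} and Buffoni \cite{Buffoni} used this to prove their stability, likewise conditional on bounds in stronger norms, and Ming, Rousset, and Tzvetkov \cite{MRT} constructed multisolitons in that regime. Without surface tension, the energy--momentum functional is infinitely indefinite. Pego and Sun \cite{PS} proved linear stability of a single small wave, and Rousset and Sun \cite{RS} extended this to transverse perturbations. Nonlinear stability for the Benney--Luke model, which is indefinite in the same way, is proved in \cite{MPQ}. All of these works concern either a finite KdV time or a neighbourhood of special solutions.

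For general data, the emergence of solitons from rapidly decaying solutions of \eqref{KdV} is due to Eckhaus and Schuur \cite{ES}. For recent results on the Benjamin--Ono equation, see \cite{BKV,GGM}. These rely on exact integrability. Resolution theorems for non-integrable equations, such as \cite{DKM}, are rare, and we know of none for the Euler equations.

We now describe the method. The only conserved quantity that we can use over arbitrarily long times is the energy. We follow the energy of the difference between the solution and a sum of solitary waves, in the manner of the relative energy method \cite{Dafermos}. We show that it flows backward past each solitary wave. This idea descends from Kato smoothing \cite{Kato} and the monotonicity formulas of Martel, Merle, and Tsai \cite{MM,MMT}. A different local energy estimate for water waves, based on momentum, appears in \cite{AIT}.

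Our remainder is as large as the solitary waves, and its energy flux has no sign at any given time. Integrability enters here, on bounded intervals of $\tau$ only. Weak limits solve \eqref{KdV}, and on average the energy of a KdV solution travels no faster than its fastest soliton. A stopping-time argument converts this into a monotonicity formula for \eqref{WW}, which bounds the total exposure of each solitary wave to the remainder. The energy that the two exchange is a time derivative, up to a small multiple of that exposure. This yields Theorem~\ref{T:spec}.

Sections~\ref{S:rel} and~\ref{S:flux} contain the fluid mechanics. Section~\ref{S:KdV} proves the facts we need about \eqref{KdV}. In Section~\ref{S:CC} we take weak limits and locate the solitary waves. The central estimate is proved in Section~\ref{S:decay}. The two theorems follow in Section~\ref{S:res} and the corollary in Section~\ref{S:orb}.

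\section{Relative energy}\label{S:rel}

In this section we derive two identities for the difference between a solution and a sum of modulated solitary waves.

From now on, solutions are $\mu$-tame and $\mu$ is small. Primes denote $\partial_X$, dots denote $d/d\tau$, and $\|\cdot\|$ is the $L^2$ norm. Unless stated otherwise, $o(1)$ is a quantity bounded by a function of $\mu$ alone that tends to zero with $\mu$. By interpolation,
\begin{equation}\label{apriori}
\|\eta\|_\infty\lesssim\mu^{\frac{17}{15}},\quad\|\eta_x\|_\infty\lesssim\mu^{\frac25},\quad\|u\|_\infty\lesssim\mu^{\frac7{12}},\quad\sup_x\int_0^h|\nabla u|^2dy\lesssim\mu^{\frac14}.
\end{equation}
For the last bound, note that $u$ is harmonic and reflects across the bed, so that $|\nabla u|\lesssim\min\{\mu^{-1/3},\|u\|_\infty/(h-y)\}$. We also have
\begin{equation}\label{q bound}
\int q^2\,dX\le\tfrac94\mu^{-3}E+o(1)\le4 .
\end{equation}

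We need the solitary waves with their sharp decay rate. The construction follows \cite{FH,PS}.

\begin{lemma}\label{L:SW}
For small $\kappa>0$ there is a travelling wave of speed $c_\kappa$, depending in a $C^1$ manner on $\kappa$, with
\[
\eta_\kappa=\kappa^2\theta_\kappa(\kappa x),\qquad u_\kappa=(\partial_y,-\partial_x)\bigl[\kappa^2\Psi_\kappa(\kappa x,y)\bigr].
\]
Here $\Psi_\kappa(Y,y)$ is defined on $\R\times[0,2]$ and vanishes at $y=0$. With $\theta_0=\frac43\sech^2$, the following hold as $\kappa\to0$, together with ten derivatives in $(Y,y)$:
\[
|\theta_\kappa-\theta_0|\le o(1)e^{-2|Y|},\quad|\Psi_\kappa-y\theta_\kappa|\lesssim\kappa^2e^{-2|Y|},\quad|\kappa\partial_\kappa(\theta_\kappa,\Psi_\kappa)|\le o(1)e^{-\frac{19}{10}|Y|}.
\]
In particular, $\partial_\kappa E(W_\kappa)=(\frac{64}9+o(1))\kappa^2>0$.
\end{lemma}

\begin{proof}
Given an even function $f$, let $F(A,B)=\frac{\cosh(\kappa BD)}{\cosh(\kappa D)}f(A)$, where $D=-i\partial_A$. Set
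\[
\kappa x=A+\kappa^2\!\int_0^AF\,dA,\qquad y=B+\kappa^2\!\int_0^BF\,dB,\qquad\Psi_\kappa=c_\kappa\int_0^BF\,dB.
\]
The map $(A/\kappa,B)\mapsto(x,y)$ is conformal for $0<B<1$, and the stream function in the moving frame is $-c_\kappa B$. With $T=\frac{\tanh\kappa D}{\kappa D}$, Bernoulli's condition on $B=1$ reads
\[
f=M_\kappa\mathcal F_\kappa(f),\quad M_\kappa=\frac{\kappa^2}{c_\kappa^2-T},\quad\mathcal F_\kappa(f)=2fTf-\bigl(\tfrac12c_\kappa^2-\kappa^2Tf\bigr)\bigl(f^2+(\kappa\partial Tf)^2\bigr).
\]
In the strip $|\operatorname{Im}\xi|\le3$, the symbol of $c_\kappa^2-T$ has modulus comparable to $\kappa^2|\xi^2+4|/(1+\kappa^2|\xi|^2)$. Consequently $M_\kappa=(3+o(1))(D^2+4)^{-1}+\tilde M_\kappa$, where the symbol of $\tilde M_\kappa$ is holomorphic and $o(1)$ in that strip.

Let $\mathcal Y_a$ be the space of even $f$ with $\cosh(aA)f\in H^{30}$. On $\mathcal Y_{19/10}$, the maps $M_\kappa\mathcal F_\kappa$ are cubic polynomials with uniformly bounded coefficients. The limiting equation $4f-f''=\frac92f^2$ is solved by $\theta_0$. The derivative at $\theta_0$ converges in norm to the compact operator $K=9(D^2+4)^{-1}\theta_0$, because $T^*\to1$ strongly. The kernel of $-\partial^2+4-12\sech^2$ is odd, so $1-K$ is invertible. The contraction principle therefore gives solutions $f_\kappa\to\theta_0$. Applying $\kappa\partial_\kappa$ to any of the multipliers gives bounded operators on $\mathcal Y_{19/10}$ that tend strongly to zero. Hence $\kappa\partial_\kappa f_\kappa\to0$.

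As $\mathcal F_\kappa(f_\kappa)\to\frac32\theta_0^2$ in $\mathcal Y_3$, the splitting of $M_\kappa$ gives $|f_\kappa-\theta_0|\le o(1)e^{-2|A|}$, and then $|F-f_\kappa|\lesssim\kappa^2e^{-2|A|}$, in both cases with derivatives. Finally, extend $F-f_\kappa$ to $0\le B\le3$ by a fixed linear extension operator and invert $(A,B)\mapsto(\kappa x,y)$, which differs from the identity by $O(\kappa^2)$.
\end{proof}

Fix $b_1,\dots,b_N>0$, allowing $N=0$. Let $\sigma_j(\tau)$ and $X_j(\tau)$ be Lipschitz functions with $|\sigma_j-b_j|\le b_j/100$. Implicit constants may depend on $\vec b$ and on the Lipschitz bounds. Let $(\eta^j,u^j)$ be the wave $W_{\mu\sigma_j}$ centred at $X=X_j$, and let $p^j=c_{\mu\sigma_j}u^j_1-\frac12|u^j|^2$. The \emph{comparison state} is
\[
\bar\eta=\sum\eta^j,\quad\bar h=1+\bar\eta,\quad\bar u=\sum u^j,\quad\bar p=\bar\eta+\sum\bigl[p^j(x,y)-p^j(x,\bar h)\bigr].
\]
In the KdV variables, $W_{\mu\sigma}$ has speed $\mathsf c(\sigma)=6\mu^{-2}(c_{\mu\sigma}-1)=4\sigma^2+o(1)$. We write $Q_j=Q_{\sigma_j}(\cdot-X_j)$, $\bar Q=\sum Q_j$, and
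\begin{gather*}
\sff_j=\dot\sigma_j\partial_\sigma Q_j-(\dot X_j-\mathsf c(\sigma_j))Q_j',\qquad\lambda_j=|\dot\sigma_j|+|\dot X_j-\mathsf c(\sigma_j)|,\\
s_j=e^{-2\sigma_j|X-X_j|},\quad s=\sum s_j,\quad\iota=\sum_{j\ne k}s_js_k,\quad f=\iota+\sum\lambda_js_j^{9/10}.
\end{gather*}
Lemma~\ref{L:SW} gives
\begin{equation}\label{bar}
|\bar\eta|+|\bar u|\lesssim\mu^2s,\qquad|\bar u-\bar\eta\eone|+|\nabla\bar u|\lesssim\mu^3s,\qquad|\partial_y\bar u_1|+|\bar p_y|\lesssim\mu^4s.
\end{equation}
The residuals $r_0=\bar\eta_t+\partial_x\int_0^{\bar h}\bar u_1\,dy$ and $\mathbf r=\bar u_t+\bar u\cdot\nabla\bar u+\nabla\bar p$ satisfy
\begin{equation}\label{resid}
\bigl|r_0+\tfrac19\mu^5{\textstyle\sum}\sff_j\bigr|+\bigl|\mathbf r+\tfrac19\mu^5{\textstyle\sum}\sff_j\eone\bigr|\lesssim\mu^5(\iota+o(1)f)+\mu^4s|\eta-\bar\eta|
\end{equation}
in $\Omega_t$. Indeed, modulation produces the terms $\sff_j$, and products of different waves produce $\iota$. The last term accounts for the extension. The Euler residual of an unmodulated wave is of the size of $\operatorname{curl}u^j$, which is $O(\mu^4s_j(y-1-\eta^j)_+)$.

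Let $S=(1-\frac12\partial_x^2)^{-1}$. We describe the remainder by
\begin{gather*}
\zeta=\eta-\bar\eta,\quad w=u-\bar u,\quad\pi=p-\bar p,\quad\ell=S\zeta,\quad z=\zeta-\ell=-\tfrac12\ell_{xx},\\
n=\int_0^hyw_2\,dy,\qquad e=\zeta^2+\int_0^h|w|^2dy,\qquad d=z^2+\int_0^h|w-\ell\eone|^2dy .
\end{gather*}
Thus $d$ measures the failure of the remainder to be a long right-going wave. The rescaled quantities are
\begin{gather*}
v=-\tfrac32\mu^{-2}\zeta,\qquad\sfl=-\tfrac32\mu^{-2}\ell,\qquad\sfn=\tfrac92\mu^{-3}Sn,\qquad\fe=\tfrac98\mu^{-4}e,\\
\fd=\fe+\sfl^2+(\sfl')^2+\sfn^2+\mu^{-6}d,\qquad\fa=\mu^{-2}\|w-\zeta\eone\|_{L^2(0,h)}+\eps_\mu\sqrt\fe .
\end{gather*}
Here $\eps_\mu\ge\mu$ tends to zero slowly enough to dominate the errors in Lemma~\ref{L:SW}. We have $\int\fe\,dX\lesssim1$ and $\fa\lesssim\sqrt\fe$, as well as the pointwise bounds
\begin{equation}\label{ptwise}
\fa+|v-\sfl|+\bigl|\sqrt\fe-|\sfl|\bigr|\le o(1)\sqrt\fd,\qquad|q-\bar Q-\sfl|\le o(1)(\sqrt\fd+s).
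\end{equation}

The first identity is a form of \eqref{KdV} whose errors are controlled by the energy. With $n_0=\int_0^hyu_2\,dy$ and $G=\frac12\eta^2+\frac16\eta^3$, define
\[
\rho=-\tfrac34\mu^{-2}\bigl(\eta+m+\partial_xn_0-\partial_x^2G\bigr).
\]
Then $\|\rho-q\|_{H^{-2}}=o(1)$. Let $\rho^j$ be the same expression formed from $(\eta^j,u^j)$. We write $\mathcal O_k(g)$ for a sum $\sum_{i\le k}\partial_X^ig_i$ with $|g_i|\lesssim g$.

\begin{lemma}\label{L:rho}
If $N=1$, then $\rho-\rho^1=v+\mathcal O_2(\fa)$ and
\[
(\rho-\rho^1)_\tau=-v'''+(6Q_1v+3v^2)'-\sff_1+\mathcal O_3\bigl(\fa+\fa\sqrt\fe+o(1)f\bigr).
\]
The same holds for $N=0$ with $\rho^1$, $Q_1$, $\sff_1$, and $f$ omitted. In particular, $\tau\mapsto\rho$ is uniformly Lipschitz in $H^{-4}$.
\end{lemma}

\begin{proof}
For any function $\phi$ we have $\partial_t\int_0^h\phi+\partial_x\int_0^h\phi u_1=\int_0^h(\partial_t+u\cdot\nabla)\phi$. Put
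\[
F_1=\tfrac12\eta^2+\int_0^h(u_1^2-u_2^2),\qquad F_2=\int_0^hyu_1u_2,\qquad F_3=G+\int_0^h\tfrac{1-y^2}2u_1 .
\]
The choices $\phi=1$, $u_1$, $yu_2$, and $\frac12(y^2-1)$ give
\begin{gather*}
\eta_t+m_x=0,\qquad m_t+\partial_x\Bigl[\int_0^h(u_1^2+p)-\tfrac12\eta^2\Bigr]=0,\\
\partial_tn_0+\partial_xF_2=\int_0^h(u_2^2+p)-h\eta,\qquad(\partial_t+\partial_x)G=n_0+\partial_xF_3.
\end{gather*}
Eliminating the pressure, we obtain the exact law
\[
\rho_\tau=\tfrac92\bigl(\mu^{-4}F_1'+\mu^{-3}F_2''+\mu^{-2}F_3'''\bigr).
\]
Now subtract the same law for the solitary wave. Denote differences by $[\,\cdot\,]$. By \eqref{apriori} and \eqref{bar}, each of $[m]-\zeta$, $\mu[n_0]$, $[G]$, and $[F_3]-\frac13\zeta$ is $O(\mu^2\fa)$. Likewise, $[F_1]-3\bar\eta\zeta-\frac32\zeta^2$ and $\mu[F_2]$ are $O(\mu^4\fa(1+\sqrt\fe))$.
\end{proof}

The second identity concerns energy. The function $\Gamma=y-1-\bar p$ vanishes at $y=\bar h$, equals $\pi$ at $y=h$, and has $\Gamma_y=1+O(\mu^4s)$. For a weight $0\le\chi(t,x)\le1$, let
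\[
E_\chi=\tfrac12\iint_{\Omega_t}\chi|w|^2+\int\chi\int_{\bar h}^h\Gamma\,dy\,dx=\bigl(\tfrac12+O(\mu^4)\bigr)\int\chi e\,dx.
\]

\begin{lemma}\label{L:energy}
We have
\begin{equation}\label{E id}
\frac{dE_\chi}{dt}=\iint_{\Omega_t}\Bigl[\tfrac12(\chi_t+u_1\chi_x)|w|^2+\chi_x\pi w_1\Bigr]+\int\!\!\int_{\bar h}^h(\chi_t+\bar u_1\chi_x)\Gamma+\tfrac2{27}\mu^6\Src(\chi),
\end{equation}
where
\begin{equation}\label{Src}
\Src(\chi)=\sum_j\int\chi\bigl(6Q_j'v^2-2\sff_jv\bigr)dX+O\Bigl(\int\bigl[(s\sqrt\fe+f)\fa+\iota\sqrt\fe\,\bigr]dX\Bigr).
\end{equation}
\end{lemma}

\begin{proof}
Multiply the equation
\begin{equation}\label{w eq}
w_t+u\cdot\nabla w+w\cdot\nabla\bar u+\nabla\pi=-\mathbf r
\end{equation}
by $\chi w$ and integrate over the material domain $\Omega_t$. With $\mathbf N=(-\eta_x,1)$, the pressure leaves the surface term $-\int\chi\Gamma\,w\cdot\mathbf N\,dx$. Differentiating the upper limit in the potential energy gives $\int\chi\Gamma\,(w+\bar u)\cdot\mathbf N\,dx$. The sum of these two terms is $\int\int_{\bar h}^h\bar u\cdot\nabla(\chi\Gamma)$. Thus \eqref{E id} holds, with last term
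\[
-\iint_{\Omega_t}\chi(w\cdot\nabla\bar u+\mathbf r)\cdot w+\int\chi\int_{\bar h}^h(\partial_t+\bar u\cdot\nabla)\Gamma .
\]
Here $(w\cdot\nabla\bar u)\cdot w=\bar\eta_x(w_1^2-w_2^2)+O(\mu^4s|w|^2)$. The function $(\partial_t+\bar u\cdot\nabla)\Gamma$ equals $-\Gamma_yr_0$ at $y=\bar h$, and its $y$-derivative is $-\bar\eta_x+O(\mu^5s+\mu^7f)$. The main term is therefore $\int\chi(-\frac32\bar\eta_x\zeta^2-2r_0\zeta)\,dx$, and \eqref{Src} follows from \eqref{resid}.
\end{proof}

\section{The energy flux}\label{S:flux}

For \eqref{KdV}, the flux of $q^2$ is $-3(q')^2-4q^3$, up to a second derivative. We now bound the flux in \eqref{E id} by the same expression, with the same constants, at all frequencies.

\begin{prop}\label{P:flux}
Let $0<\gamma\le1$, let $Z(\tau)$ be Lipschitz, and put
\begin{equation}\label{weight}
\chi=\bigl(1+e^{-\gamma(X-Z(\tau))}\bigr)^{-1},\qquad\omega=\chi'\sim\gamma e^{-\gamma|X-Z|}.
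\end{equation}
There are a function $\cE_\chi(\tau)=(1+o(1))\int\chi\fe\,dX$ and an absolute constant $c_0>0$ such that for all $\nu\in(0,1)$,
\[
\dot\cE_\chi\le\cR_\chi-\int\omega\Bigl[3(1-\nu)\sfn^2+4\sfl^3+(\dot Z-\nu)\fe+\bigl(c_0\nu-C\gamma-o(1)\bigr)\fd\Bigr]dX,
\]
where $\cR_\chi=\Src(\chi)+C\int\omega(s\fe+f^2)\,dX$.
\end{prop}

\begin{proof}
We work in the original variables. There $\chi_x=\mu\omega$, $\chi_t=-\mu(1+\frac16\mu^2\dot Z)\omega$, and $|\omega_x|+|\omega_t|\lesssim\gamma\mu\omega$. Let $\|\cdot\|_\omega$ be the $L^2$ norm with weight $\omega$, over $\R$ or $\Omega_t$, and let
\[
\cD=\int\omega(d+\mu^2e+\mu^6f^2)\,dx .
\]
By Schur's test, conjugation by $\sqrt\omega$ changes $S$ and $\partial_xS$ by $O(\mu)$ in operator norm. By \eqref{apriori}, the functions $\eta$, $\zeta$, and $\ell$ are $o(\mu)$, and $w=o(1)$.

\emph{Step 1: incompressibility.} Let $h_0=\inf_xh$ and $k(y)=\frac32h_0^{-3}(h_0^2-y^2)_+$. Then $\int_0^hk=1$ and $\int_0^h(1-k)^2=\frac15+o(1)$. Integrating $\operatorname{div}w=0$ against $k$ gives
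\begin{equation}\label{incomp}
\partial_x\Bigl[\ell+\int_0^hk(w_1-\ell)\,dy\Bigr]=-3n+o(1)\|w_2\|_{L^2(0,h)}.
\end{equation}
As $\ell_x=\partial_xS\ell+\partial_xSz$, it follows that $\|\ell_x\|_\omega^2\lesssim\int\omega d$. Hence
\begin{equation}\label{d controls}
\int\omega\fd\lesssim\int\omega(\fe+\mu^{-6}d).
\end{equation}
Next, $\zeta_t=-\partial_x[\int_0^hw_1+\int_{\bar h}^h\bar u_1]-r_0$. Combining this with \eqref{incomp} yields
\begin{equation}\label{ell t}
\Bigl\|\ell_t-3Sn+\partial_xS\int_0^h(1-k)(w_1-\ell)\,dy\Bigr\|_\omega=o(\cD^{1/2}).
\end{equation}

\emph{Step 2: the pressure.} We claim that
\begin{equation}\label{pressure}
\|\pi-\ell\|_\omega\le\tfrac1{\sqrt5}\|z\|_\omega+o(\cD^{1/2}).
\end{equation}
Let $F=\sqrt\omega(\pi-\ell)$. Solve $-\Delta g=F$ in $\Omega_t$, with $g=0$ on the surface and $g_y=0$ on the bed. Then $g\in H^2$, $\|g\|_{H^1}\lesssim\|F\|$, and integration by parts gives
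\[
\|\nabla^2g\|^2=\|F\|^2+\int\eta_{xx}\,g_y(x,h)^2\,dx .
\]
In the last integral, replace $g_y(x,h)^2$ by its average over $h-\vartheta<y<h$. This costs $O(\|\eta_{xx}\|_\infty\vartheta^{1/2}\|g\|_{H^2}^2)$. After integration by parts in $x$, the new integral is $O(\|\eta_x\|_\infty\vartheta^{-1/2}\|g\|_{H^2}^2)$. With $\vartheta=\mu^{11/15}$, both coefficients are $O(\mu^{1/30})$. So $\|\nabla^2g\|\le(1+o(1))\|F\|$.

Put $\tilde g=\sqrt\omega g$. Since $\ell_{xx}=-2z$, and $\pi-\ell=z+O(\mu^4|\zeta|)$ on the surface, Green's formula gives
\[
\|F\|^2=\iint\nabla\pi\cdot\nabla\tilde g-\int\sqrt\omega z\Bigl[g_y(x,h)+2\int_0^hg\,dy\Bigr]dx+o(1)\|F\|\bigl(\|F\|+\cD^{1/2}\bigr).
\]
We have $\int_0^hy^2g_{yy}\,dy=h^2g_y(x,h)+2\int_0^hg\,dy$. So the middle term is at most $(5^{-1/2}+o(1))\|z\|_\omega\|F\|$.

For the first term we use \eqref{w eq}. Split $w=w^\flat+w^\sharp$ with $w^\flat=(\ell,-y\ell_x)$. Both parts are divergence-free and tangent to the bed. The same is then true of $w_t$ and of the Lie bracket $u\cdot\nabla w^\sharp-w^\sharp\cdot\nabla u$, so these two fields are orthogonal to $\nabla\tilde g$. Therefore
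\[
\iint\nabla\pi\cdot\nabla\tilde g=-\iint\bigl(w^\sharp\cdot\nabla u+u\cdot\nabla w^\flat+w\cdot\nabla\bar u+\mathbf r\bigr)\cdot\nabla\tilde g .
\]
By Step 1, $\|w^\sharp\|_\omega+\|\nabla w^\flat\|_\omega\lesssim\cD^{1/2}$. Moreover, $\int\sup_y(|g|^2+|\nabla g|^2)\,dx\lesssim\|F\|^2$. By \eqref{apriori}, \eqref{bar}, and \eqref{resid}, the right side is $o(\cD^{1/2})\|F\|$. This proves \eqref{pressure}.

\emph{Step 3: the flux.} Write $\pi w_1=(\pi-\ell)(w_1-\ell)+\ell(w_1-\ell)+\ell\pi$. For the last product, use $\int_0^h\pi=h\Gamma(x,h)-\int_0^hy\pi_y$ and the second component of \eqref{w eq}. With $J=\iint\omega\ell yw_2$, we find
\begin{align*}
\iint\omega\ell\pi&=\int\omega h\ell\zeta+\frac{dJ}{dt}-\iint w_2(\partial_t+u\cdot\nabla)(\omega\ell y)+o(\cD)\\
&=\int\omega h\ell\zeta+\frac{dJ}{dt}-\int\omega n\ell_t+O(\gamma\cD)+o(\cD).
\end{align*}
We combine this with the algebraic identity
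\[
-\tfrac12e+\int_0^h\ell(w_1-\ell)\,dy+h\ell\zeta=-\tfrac12d+\eta\bigl(\tfrac12\ell^2+\ell z\bigr).
\]
Each of the cubic terms $\int\omega\eta(\frac12\ell^2+\ell z)$ and $\frac12\iint\omega u_1|w|^2$ equals $\frac12\int\omega\ell^3+O(\mu^2\int\omega se)+o(\cD)$. Thus \eqref{E id} becomes
\begin{multline}\label{flux}
\mu^{-1}\Bigl[\frac d{dt}(E_\chi-\mu J)-\tfrac2{27}\mu^6\Src(\chi)\Bigr]\\
=\mathcal Q+\int\omega\bigl(\ell^3-\tfrac1{12}\mu^2\dot Ze\bigr)+O\Bigl(\gamma\cD+\mu^2\!\int\omega se\Bigr)+o(\cD),
\end{multline}
where $\mathcal Q=-\frac12\int\omega d+\iint\omega(\pi-\ell)(w_1-\ell)-\int\omega n\ell_t$.

Let $A=\|w_1-\ell\|_\omega$ and $\tilde n=\sqrt\omega n$. By \eqref{ell t} and \eqref{pressure},
\[
\mathcal Q\le-\tfrac12\bigl(A^2+\|z\|_\omega^2+\|w_2\|_\omega^2\bigr)+\tfrac A{\sqrt5}\bigl(\|z\|_\omega+\|\partial_xS\tilde n\|\bigr)-3\langle\tilde n,S\tilde n\rangle+o(\cD).
\]
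We estimate this in two ways, using $3\|\tilde n\|^2\le(1+o(1))\|w_2\|_\omega^2$. First, $\|\partial_xS\|=2^{-1/2}$ and $\frac15+\frac1{30}<\frac14$, so
\[
\mathcal Q\le-\tfrac14\int\omega d+o(\cD).
\]
Second, maximizing over $\|z\|_\omega$ and $A$ and then comparing symbols,
\[
\mathcal Q\le-\bigl\langle\tilde n,(\tfrac32+3S+\tfrac18\partial_x^2S^2)\tilde n\bigr\rangle+o(\cD)\le-\tfrac92\|Sn\|_\omega^2+o(\cD).
\]
Take $\nu$ times the first bound plus $1-\nu$ times the second. The proposition follows from \eqref{d controls} and \eqref{flux}, with $\cE_\chi=\frac94\mu^{-3}(E_\chi-\mu J)$.
\end{proof}

Since $\|\sfl\|\lesssim1$, Sobolev embedding on unit intervals gives the crude bound
\begin{equation}\label{crude}
\int\omega|\sfl|^3\lesssim\Bigl(\int\omega\fe\Bigr)^{1/2}\Bigl(\int\omega\fd\Bigr)^{1/2}.
\end{equation}

\section{Propagation under the KdV flow}\label{S:KdV}

In this section, $q$ denotes a solution of \eqref{KdV}, which is globally well-posed in $L^2$ \cite{Bourgain}. We determine how fast its eigenfunctions and its energy travel. For rapidly decaying data much more is known \cite{ES}, but our limits have no such decay. We use the commutation method \cite{DT}. The idea of transferring decay through the Miura map comes from \cite{BK,MV}.

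For $g\in L^2$, let $-\beta_j(g)^2$ be the negative eigenvalues of $-\partial^2+g$, with the same conventions as for $\kappa_j$. They are simple, continuous on $L^2$, and conserved by \eqref{KdV}.

Suppose that $\|g\|\le3$ and that $\kappa\lesssim1$ exceeds $\beta_1(g)$ by a definite amount. The form of $-\partial^2+g+\kappa^2$ is then comparable to the squared $H^1$ norm. So its Green's function satisfies $\mathsf G(X,X)\sim1$ and $0<\mathsf G(X,Y)\lesssim1$. Let $\phi_\pm$ be the positive solutions that decay at $\mp\infty$, and write $\phi_\pm'/\phi_\pm=\pm\kappa+r_\pm$. Integrating $(e^{\kappa X}(\phi_+'-\kappa\phi_+))'=e^{\kappa X}g\phi_+$ and its mirror image, we obtain
\begin{equation}\label{Riccati}
|r_\pm|\lesssim e^{-\kappa|\cdot|}*|g|,\qquad2\kappa+r_+-r_-=\mathsf G(X,X)^{-1}\sim1 .
\end{equation}

Now suppose $\beta=\beta_1(g)>0$. Let $\psi>0$ be the normalized ground state and $\sfw=\psi'/\psi$. Then $g=\sfw'+\sfw^2-\beta^2$, and we set $\tilde g=-\sfw'+\sfw^2-\beta^2$. Applying \eqref{Riccati} to the tails of $g$ shows that $\sfw\pm\beta\in H^1(\R_\pm)$ and that $g\mapsto\tilde g$ is continuous in $L^2$. Commutation and direct integration give
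\begin{equation}\label{Darboux}
\beta_j(\tilde g)=\beta_{j+1}(g),\quad\|g\|^2=\|\tilde g\|^2+\tfrac{16}3\beta^3,\quad\text{and so}\quad\tfrac{16}3\sum_j\beta_j(g)^3\le\|g\|^2.
\end{equation}
If $q$ solves \eqref{KdV}, then so does $\tilde q$, and
\begin{equation}\label{w law}
\sfw_\tau=\bigl((2q-4\beta^2)\sfw-q'\bigr)'.
\end{equation}
The function $\kappa+r_+$ obeys \eqref{w law} with $\kappa$ in place of $\beta$. These facts are classical for Schwartz solutions and extend by continuity.

\begin{lemma}\label{L:ground}
If $\|g\|\le3$ and $\beta=\beta_1(g)>0$, then there is $x_0\in\R$ such that
\begin{gather*}
\psi\lesssim e^{-c|\cdot-x_0|},\qquad|\sfw+\beta\tanh\beta(\cdot-x_0)|\lesssim e^{-c|\cdot|}*|\tilde g|,\\
|g-Q_\beta(\cdot-x_0)|\lesssim|\tilde g|+e^{-c|\cdot|}*|\tilde g|.
\end{gather*}
The constants depend only on a lower bound for $\beta_1(g)-\beta_2(g)$.
\end{lemma}

\begin{proof}
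Apply \eqref{Riccati} to $\tilde g$ with $\kappa=\beta$. The function $1/\psi$ is a positive solution that grows at both ends, so $1/\psi=\phi_++\phi_-$ after normalization. The function $\varphi=\frac12\ln(\phi_+/\phi_-)$ satisfies $\varphi'=\beta+\frac12(r_+-r_-)\sim1$. Let $x_0$ be its zero. As $\phi_+\phi_-$ is a multiple of $\mathsf G(X,X)$, we have $\psi\sim\sech\varphi$. The other two bounds follow from \eqref{Riccati} and the identities
\[
-\sfw=\tfrac12(r_++r_-)+\varphi'\tanh\varphi,\qquad g+\tilde g=2(\sfw^2-\beta^2).\qedhere
\]
\end{proof}

Let $\Phi(g)=-\int[3(g')^2+4g^3]$. Note that $\Phi(Q_\beta)=4\beta^2\|Q_\beta\|^2$.

\begin{lemma}\label{L:KdV}
Let $q$ solve \eqref{KdV} with $\|q\|\le3$. For $\beta_j>0$, let $x_j(\tau)$ be the median of the square of the $j$th eigenfunction. Then the following hold as $\tau,T\to\infty$.
\begin{enumerate}
\item[(a)] $x_j(\tau)/\tau\to4\beta_j^2$.
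\item[(b)] If $q(0)\in H^1$ and $V>4\beta_2^2$, then $\|q(\tau)-Q_{\beta_1}(\cdot-x_1(\tau))\|_{L^2(X>V\tau)}\to0$. Here $Q_0=0$.
\item[(c)] If $q(0)\in H^1$, then
\[
\limsup\frac1T\int_0^T\Phi(q)\,d\tau\le4\beta_1^2\|Q_{\beta_1}\|^2+4\beta_2^2\bigl(\|q\|^2-\|Q_{\beta_1}\|^2\bigr).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By Lemma~\ref{L:ground}, $\sfw+\beta_1\sgn(\cdot-x_1)$ is bounded in $L^2\cap L^\infty$, uniformly in time. Let $R=T+\sup_{[0,T]}|x_1|$. Test \eqref{w law} against $\theta(X/R)$, where $\theta$ is an even cutoff equal to one on $[-1,1]$. This gives
\[
2\beta_1[x_1(\tau)-x_1(0)]=8\beta_1^3\tau+O(\sqrt R)\quad\text{for }0\le\tau\le T.
\]
Hence $R\lesssim T$, and (a) holds for $j=1$. The higher eigenfunctions of $q$ are constant multiples of $\partial+\sfw$ applied to the eigenfunctions of $\tilde q$. They are therefore exponentially localized at the same places, and (a) follows by induction.

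(b) The solution is bounded in $H^1$. Take $\kappa>\beta_1$ and $r=r_+$, so that $q=r'+2\kappa r+r^2$ and $r_\tau=-r'''+6(r^2+2\kappa r)r'$. For the weight \eqref{weight} with $Z=X_0+6\kappa^2\tau$ and $\gamma$ small,
\[
\frac d{d\tau}\int\chi r^2\le\int\omega\bigl[-3(r')^2-(3r^2+8\kappa r+6\kappa^2-\gamma^2)r^2\bigr]\le0.
\]
Since $X_0$ is arbitrary and $r$ is bounded in $H^2$, we get
\begin{equation}\label{ahead}
\|q(\tau)\|_{L^2(X>V\tau)}\to0
\end{equation}
for all $V>6\beta_1^2$.

In fact, \eqref{ahead} holds for all $V>4\beta_1^2$. To see this, remove eigenvalues until the largest remaining parameter $\beta$ satisfies $6\beta^2\le4\beta_1^2$. Then restore them one at a time. By Lemma~\ref{L:ground} and (a), each step preserves \eqref{ahead} for all $V>4\beta_1^2$. Applying this conclusion to $\tilde q$ and using Lemma~\ref{L:ground} once more proves (b), with $x_0$ in place of $x_1$. The ground state then converges to that of the soliton, so $x_1-x_0\to0$.

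(c) Let $A$ be large. Let $\Theta$ be smooth and bounded, with $0\le\Theta'\le1$ and $\Theta(Y)=Y$ for $|Y|\le A$. The local conservation law for $q^2$ gives
\[
\frac1T\int_0^T\Phi(q)\le\Bigl[\int\Theta(X/T)q^2\Bigr]_{\tau=0}^{\tau=T}+C\sup_{\tau\le T}\int_{|X|>AT}q^2+O(T^{-2}).
\]
The same law shows that the supremum is $O(1/A)$ in the limit. The contribution of $\tau=0$ tends to zero. By (a) and (b), that of $\tau=T$ has the asserted upper limit. Now let $A\to\infty$.
\end{proof}

We also need a linear version of (b).

\begin{lemma}\label{L:lin}
Let $a>0$, $Q=Q_\beta$, and $\mathcal A=-\partial^3+4\beta^2\partial+6\partial Q$. Suppose that $\phi\in L^2([0,T];H^1)$ is orthogonal to $Q$ and $Q'$, and that $\phi_\tau=\mathcal A\phi+a_1\partial_\beta Q+a_2Q'$ with $a_1,a_2\in L^2(0,T)$. Then
\[
\int_0^T\!\!\int e^{-a|Y|}\phi^2\,dY\,d\tau\lesssim_{a,\beta}\frac1T\int_0^T\|\phi\|^2\,d\tau .
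\]
\end{lemma}

\begin{proof}
As $\mathcal A^*Q=0$, we have $a_1=0$. Let
\[
M_+=Q^{-1}\partial Q,\quad M_-=-Q\partial Q^{-1},\quad\mathcal A_0=-\partial^3+4\beta^2\partial,\quad\mathcal B=\mathcal A_0+3\partial Q.
\]
Linearizing the two Miura maps at $\sfw=-\beta\tanh\beta Y$ gives $\mathcal AM_+=M_+\mathcal B$ and $\mathcal A_0M_-=M_-\mathcal B$. Also $M_+Q=2Q'$ and $M_-Q=0$.

Since $\phi\perp Q$, we may write $\phi=M_+r$ with $\|r\|_{H^1}\lesssim\|\phi\|$. Then $r_\tau=\mathcal Br+\frac12a_2Q$. So $\tilde\phi=M_-r$ solves $\tilde\phi_\tau=\mathcal A_0\tilde\phi$, and its norm is constant and $\lesssim\|\phi(\tau)\|$. The group velocity of $\mathcal A_0$ has modulus at least $4\beta^2$. By Plancherel, $\sup_Y\int|\tilde\phi|^2d\tau\lesssim\|\tilde\phi\|^2$. Finally, $r=cQ-Q\int_0^Y\tilde\phi/Q$, and so
\[
\phi=2cQ'+O\bigl(|\tilde\phi|+e^{-2\beta|\cdot|}*|\tilde\phi|\bigr).
\]
The coefficient $c$ is controlled by the condition $\phi\perp Q'$.
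\end{proof}

\section{Concentration compactness}\label{S:CC}

We return to water waves, with $q$ as in \eqref{q def}. Time intervals are now measured in $\tau$, and $\beta_j(\tau)=\beta_j(q(\tau))=\kappa_j/\mu$. Our aim is to identify weak limits as $\mu\to0$ and to choose a comparison state. We pass to subsequences without comment.

\begin{prop}\label{P:limit}
Let $\mu_n\to0$ and consider $\mu_n$-tame solutions on $[0,T_n]$. Suppose that, after spatial translations, $q_n(0)\rightharpoonup q_\infty(0)$ in $L^2$. Let $q_\infty$ solve \eqref{KdV} with this data. Then $q_n(\tau_n)\rightharpoonup q_\infty(\tau)$ whenever $\tau_n\in[0,T_n]$ and $\tau_n\to\tau<\infty$.

Suppose also that $T_n\to\infty$ and that comparison states with $\bar Q_n\to\bar Q_\infty$ locally uniformly are given. Put $v_\infty=q_\infty-\bar Q_\infty$. Then, on compact sets of space-time, $\fd_n$ is bounded in $L^1$, $\fe_n\to v_\infty^2$ in $L^1$, $\sfl_n\to v_\infty$ in $L^3$, and both $\sfl_n'$ and $\sfn_n$ converge weakly in $L^2$ to $v_\infty'$.
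\end{prop}

\begin{proof}
Apply Proposition~\ref{P:flux} and \eqref{crude} with $N=0$, $\nu=\frac12$, $\dot Z$ large, and $\gamma$ small. This bounds $\fd_n$ locally in $L^1$, uniformly under translations. By Lemma~\ref{L:SW}, changing the comparison state changes $\sqrt\fd$ by $O(s)$, so the bound holds for any $N$.

By Lemma~\ref{L:rho} and Arzel\`a--Ascoli, a subsequence of $q_n(\tau)$ converges weakly, locally uniformly in $\tau$, to some weakly continuous $q_*$. The functions $\sfl_n$ are bounded in $L^\infty L^2\cap L^2H^1_{\rm loc}$. So \eqref{ptwise}, interpolation, and \eqref{incomp} give the other convergence statements. By Lemma~\ref{L:rho}, $q_*$ solves \eqref{KdV} in distributions.

Distributional solutions are unique in $C_\tau L^2$ by Zhou's theorem \cite{Zhou}. It therefore suffices to check that $\|q_*(\tau)\|$ is constant. We use the conserved functionals $\alpha(\kappa;\cdot)$ of \cite[Lemma~2.1]{KV}. They satisfy $8\kappa^3\alpha(\kappa;g)\to\|g\|^2$ as $\kappa\to\infty$. For large $\kappa$, their gradients are bounded in $H^2$ on $\{\|g\|\le2\}$ by \cite[Proposition~A.2]{KV19}. A mollification $q^\eps_*$ solves \eqref{KdV} with forcing $3[(q_*^2)^\eps-(q_*^\eps)^2]'$, and the bracket tends to zero in $L^1$. Hence $\alpha(\kappa;q_*)$ is constant, and so is $\|q_*\|$.
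\end{proof}

The next lemma is an $L^2$ counterpart of the sharing of eigenvalues among profiles in \cite[\S5]{KV}.

\begin{lemma}\label{L:prof}
Let $g_n$ be bounded in $L^2$ and let $\theta>0$. Along a subsequence there are finitely many mutually diverging sequences $x_n^i$ such that $g_n(\cdot+x_n^i)\rightharpoonup g^i$, and such that every subsequential weak limit along translations diverging from all the $x_n^i$ has norm at most $\theta$. Finitely many prescribed, mutually diverging sequences may be included.

Suppose $\frac{16}3b^3\ge\theta^2$. Then the limits of $\beta_j(g_n)$ that exceed $b$ are exactly the numbers $\beta_k(g^i)>b$, counted with multiplicity. The corresponding spectral subspaces are asymptotically spanned by the translated eigenfunctions of the $g^i$.
\end{lemma}

\begin{proof}
Add new sequences for as long as a weak limit of norm greater than $\theta$ remains. This terminates because $\sum\|g^i\|^2\le\liminf\|g_n\|^2$.

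If $\psi$ is an eigenfunction for $g^i$, then $(g_n(\cdot+x_n^i)-g^i)\psi\to0$ in $H^{-1}$. So the translated eigenfunctions are asymptotically orthonormal approximate eigenfunctions for $g_n$. Suppose they failed to span the subspace belonging to the eigenvalues that converge to some $-\beta^2<-b^2$. Take unit vectors $\phi_n$ in that subspace that are orthogonal to them. These are bounded in $H^2$, and $\beta^2\le\liminf\|g_n\|\|\phi_n\|_\infty$. Suitable translates thus converge weakly to a non-zero eigenfunction of a weak limit of translates of $g_n$. By \eqref{Darboux}, that limit has norm greater than $\theta$, so it is a translate of some $g^i$. This contradicts the orthogonality.
\end{proof}

By Proposition~\ref{P:limit}, sequences $x_n^i$ that serve for $q_n(0)$ also serve for $q_n(\tau_n)$ when $\tau_n$ is bounded. Since \eqref{KdV} is isospectral, we deduce that for each fixed $T$,
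\begin{equation}\label{short}
\sup_j|\beta_j(\tau)-\beta_j(\tau')|=o(1)\quad\text{whenever }|\tau-\tau'|\le T.
\end{equation}

For the rest of this section and the next, fix
\begin{equation}\label{fixed}
b_1\ge\dots\ge b_N>b_*>0\quad\text{and}\quad4b_*^2<V_0<V_1<4b_N^2 .
\end{equation}
Conditions involving $b_N$ are void when $N=0$. Constants may depend on these numbers, but never on the time interval. We call an interval $I$ \emph{$\delta$-admissible} if $\mu\le\delta$ and
\[
|\beta_j(\tau)-b_j|\le\delta\ \text{ for }j\le N,\qquad\beta_{N+1}(\tau)\le b_*\qquad\text{for all }\tau\in I.
\]
The parameter $\delta$ will be reduced finitely many times.

A \emph{cluster} is a maximal set of indices sharing the same value $b_j$. Its \emph{spread} is $\max|\beta_j(\tau)-\beta_k(\tau)|$, taken over its members. For each cluster, sum the squares of the corresponding normalized eigenfunctions. As $j$ runs through the cluster, let $y_j(\tau)$ be the points to the right of which this density has mass $\frac12,\frac32,\dots$. Since each profile has simple spectrum, Lemma~\ref{L:prof} gives the following.

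\begin{itemize}
\item[($*$)] Consider a sequence of states in admissible intervals for which the spreads tend to zero. Then the points $y_j$ of any one cluster diverge from each other. If $q_n(\cdot+x_n)\rightharpoonup g$, then the numbers $\beta_k(g)>b_*$ are the limits of $\beta_j(q_n)$ for those $j$ for which $y_j-x_n$ is bounded. For such $j$, $y_j-x_n$ converges to the median of the corresponding squared eigenfunction of $g$.
\end{itemize}

We will use the following stopping-time argument three times. Say that a property of time intervals holds \emph{piecewise} if there is $T_0$ such that, for small $\delta$, every bounded subinterval of $I$ splits into consecutive pieces of length at most $T_0$, all but the last of which have the property. For this it suffices that whenever $[\tau,\tau+T_0]\subset I$, some $[\tau,\tau+T]$ with $1\le T\le T_0$ has the property. If no such $T_0$ and $\delta$ exist, we obtain a \emph{bad sequence}: solutions with $\delta_n\to0$ and $[0,n]\subset I_n$, for which the property fails on $[0,T]$ for every $T\in[1,n]$.

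Fix $\nu_0>0$ smaller than a third of $4b_N^2-V_1$ and of each non-zero $4|b_j^2-b_k^2|$.

\begin{lemma}\label{L:Z}
On an admissible interval there are Lipschitz functions $Z_j$ with $|Z_j-y_j|\lesssim1$ and $|\dot Z_j-4b_j^2|\le\nu_0$.
\end{lemma}

\begin{proof}
By Proposition~\ref{P:limit} and ($*$), the motion of $y_j$ along any sequence with $\delta_n\to0$ converges to that of a median for a KdV solution. So $y_j$ moves a bounded distance in bounded time. By Lemma~\ref{L:KdV}(a), there is no bad sequence for the property that the mean velocity of $y_j$ lies within $\nu_0$ of $4b_j^2$. Interpolate $y_j$ linearly on the resulting pieces, using the slope $4b_j^2$ on the last one.
\end{proof}

An admissible interval is \emph{$\delta$-separated} if $|y_j-y_k|\ge1/\delta$ on it whenever $b_j\ne b_k$. By ($*$), all the distances $|y_j-y_k|$ are then large when $\delta$ is small.

Fix $a>0$ with $a\le b_N/10$ and $4a\le c$, where $c$ is the rate in Lemma~\ref{L:ground} for the gap $\frac12(b_N-b_*)$. Given a comparison state, put
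\begin{gather*}
\cN_j^2=\int e^{-a|X-X_j|}\fe,\qquad\cN^2=\sum_j\cN_j^2,\qquad\cM^2=\sum_j\int e^{-a|X-X_j|}\fd,\\
\cI=\sum_{j\ne k}e^{-a_{jk}|X_j-X_k|},\qquad\Delta=\inf_I\min_{j\ne k}|X_j-X_k|,
\end{gather*}
where $a_{jk}=\frac32b_j$ if $b_j=b_k$, and $a_{jk}=a$ otherwise. For distinct $i,j,k$,
\begin{equation}\label{overlap}
s_js_k\lesssim\cI e^{-a|X-X_j|},\qquad\int s_j^{9/10}s_k\lesssim\cI,\qquad\int s_is_js_k\lesssim\cI^2,
\end{equation}
and $\int s_js_k\lesssim\cI^2$ if $b_j\neq b_k$. Finally, let $\|g\|_*=\|g\sech\|_{H^{-4}}$ and $D_j=\|q(\cdot+y_j)-Q_{b_j}\|_*$.

\begin{lemma}\label{L:mod}
On a separated interval there is a comparison state with uniformly Lipschitz parameters such that the following hold.
\begin{enumerate}
\item[(i)] $|\sigma_j-b_j|+|X_j-y_j|\lesssim D_j+o(1)\lesssim1$.
\item[(ii)] When $D_j$ is small, $\rho-\rho^j$ is orthogonal to $Q_{b_j}(\cdot-X_j)$ and $Q_{b_j}'(\cdot-X_j)$.
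\item[(iii)] $D_j\to0$ uniformly as $\delta+\cN_j\to0$.
\item[(iv)] $\lambda_j\lesssim\cN_j+\cI$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $C_1$ bound $|Z_j-y_j|$. The function
\[
\tilde D_j=\inf_{|x-Z_j|\le C_1}\|\rho(\cdot+x)-Q_{b_j}\|_*\le D_j+o(1)
\]
is uniformly Lipschitz in $\tau$. Let $d_0$ be small. Where $\tilde D_j<3d_0$, all the nearly minimizing $x$ are close together. There the implicit function theorem gives a locally unique pair $(\sigma,X)$ that satisfies the orthogonality conditions. Indeed, the Jacobian is close to a diagonal matrix with the non-zero entries $-\langle\partial_\sigma Q_\sigma,Q_\sigma\rangle$ and $\|Q_\sigma'\|^2$. This pair is uniformly Lipschitz in $\tau$. Define
\[
(\sigma_j,X_j)=\vartheta(\tilde D_j)(\sigma,X)+(1-\vartheta(\tilde D_j))(b_j,Z_j),
\]
where $\vartheta$ is a cutoff equal to one on $[0,d_0]$ and to zero on $[2d_0,\infty)$. This gives (i) and (ii).

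If $\delta+\cN_j\to0$, the weak limits of $q$ at $X_j$ are solitons. By ($*$), they have parameter $b_j$ and centre $y_j$. This proves (iii). Consequently $\cN_j\gtrsim1$ where $\tilde D_j\ge d_0$, and (iv) is trivial there. Elsewhere, (iv) follows by differentiating the orthogonality conditions and applying Lemma~\ref{L:rho} to the single wave $j$, together with \eqref{overlap}.
\end{proof}

We use this comparison state from now on.

\begin{lemma}\label{L:tri}
Consider separated intervals $I_n\supset[0,n]$ with $\delta_n\to0$. Every limit $v_\infty$ in Proposition~\ref{P:limit} is of one of three types.
\begin{enumerate}
\item[(1)] $v_\infty\equiv0$.
\item[(2)] $\int_0^T\|v_\infty'\|^2\,d\tau=\infty$ for all $T>0$.
\item[(3)] $v_\infty$ is bounded in $H^1$. As $\tau,T\to\infty$, we have $\|v_\infty\|^2\to\mathsf m>0$, $\|v_\infty\|_{L^2(X>V_0\tau)}\to0$, and $\limsup\frac1T\int_0^T\Phi(v_\infty)\le4b_*^2\mathsf m$.
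\end{enumerate}
\end{lemma}

\begin{proof}
If $q_\infty(0)\notin H^1$, then $q_\infty(\tau)\notin H^1$ for all $\tau$, and (2) holds. Suppose now that $q_\infty(0)\in H^1$. At most one $y_j$ stays bounded. If none does, then $v_\infty=q_\infty$ and $\beta_1(q_\infty)\le b_*$. Lemma~\ref{L:KdV} then gives (1) or (3).

If $y_j$ stays bounded, then $\beta_1(q_\infty)=b_j$ and $\beta_2(q_\infty)\le b_*$. If $q_\infty$ is a soliton, Lemma~\ref{L:mod}(i) gives (1). Otherwise $\mathsf m=\|q_\infty\|^2-\|Q_{b_j}\|^2$ is positive, by \eqref{Darboux} and Lemma~\ref{L:ground}. By Lemmas~\ref{L:KdV}(b) and~\ref{L:mod}(i), the limiting parameters approach $(b_j,x_1(\tau))$, and $v_\infty\to0$ in $L^2(X>V_0\tau)$. Hence $\|v_\infty\|^2\to\mathsf m$ and $\Phi(q_\infty)-\Phi(v_\infty)\to\Phi(Q_{b_j})$. Now (3) follows from Lemma~\ref{L:KdV}(c).
\end{proof}

\section{Local energy decay}\label{S:decay}

This section establishes the following bound, which does not depend on the length of the interval.

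\begin{prop}\label{P:key}
If $\delta$ is small, then $\int_I(\cM^2+\cI^2)\,d\tau\lesssim1$ on every $\delta$-separated interval $I$.
\end{prop}

The proof needs four lemmas. It suffices to treat compact intervals, on which all the integrals below are finite. The first lemma says that the energy of the remainder travels more slowly than $V_0$.

\begin{lemma}[Monotonicity]\label{L:mono}
Let $\gamma$ and $\delta$ be small, and let $\chi$ be as in \eqref{weight} with $V_0\le\dot Z\lesssim1$. Then for $[\tau_0,\tau_1]\subset I$,
\[
\sup_{[\tau_0,\tau_1]}\cE_\chi+\int_{\tau_0}^{\tau_1}\!\!\int\omega\fd\lesssim\cE_\chi(\tau_0)+\sup_{\tau\in[\tau_0,\tau_1]}\int_{\tau_0}^\tau\cR_\chi,
\]
with a constant independent of $\gamma$.
\end{lemma}

\begin{proof}
Let $\nu>0$ be small, and put
\[
\mathfrak g=-3(1-\nu)\sfn^2-4\sfl^3-(V_0-\nu)\fe-\tfrac12c_0\nu\fd .
\]
Proposition~\ref{P:flux} gives $\dot\cE_\chi+\frac14c_0\nu\int\omega\fd\le\int\omega\mathfrak g+\cR_\chi$. We claim that $\iint\omega\mathfrak g\le0$ holds piecewise, with the same $T_0$ for all small $\gamma$. On the last piece, \eqref{crude} and $\omega\le\gamma\chi$ give $\iint\omega\mathfrak g\lesssim\gamma T_0\sup\cE_\chi$. This can be absorbed, so the claim implies the lemma.

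Suppose there is a bad sequence, with $\gamma_n\to0$. Apply Lemma~\ref{L:prof} to $q_n(0)$ with $\theta\ll\nu$. Take the $x_n^i$ to be integers, and include among them the integer parts of the $y_j(0)$. Each $x_n^i$ gives a limit $v^i$. Call $i$ \emph{active} if $v^i\not\equiv0$.

On $[0,T]\times[x_n^i-R,x_n^i+R]$, the ratio $\omega_n/\omega_n(0,x_n^i)$ tends uniformly to one. By Proposition~\ref{P:limit}, the integral of $\omega_n\mathfrak g_n/\omega_n(0,x_n^i)$ over this box has upper limit at most
\begin{equation}\label{box}
\int_0^T\!\!\int_{-R}^R\Bigl[-3(1-\nu)(\partial_Xv^i)^2-4(v^i)^3-(V_0-\nu)(v^i)^2\Bigr].
\end{equation}
On $(-R,R)$ we have $\int|v^i|^3\lesssim\|v^i\|\|v^i\|_{H^1}$. So for a limit of type (2), the expression \eqref{box} tends to $-\infty$ as $R\to\infty$. For a limit of type (3), its limit as $R\to\infty$ is at most
\[
\int_0^T\Bigl[(1-2\nu)\Phi(v^i)-(V_0-C\nu)\|v^i\|^2\Bigr]d\tau.
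\]
This is negative for all large $T$, provided $\nu$ is small in terms of $V_0-4b_*^2$. There are finitely many profiles. So we can fix $T$ such that, for all large integers $R$, every active box contributes negatively when $n$ is large.

Now let $K$ be a unit interval with integer endpoints lying outside the active boxes. If $R$ and then $n$ are large, the norm of $q_n-\bar Q_n$ in $H^1(K)^*$ is at most $2\theta$, uniformly in $K$ and in $\tau\in[0,T]$. Indeed, along any sequence of such intervals, the weak limit either has norm at most $\theta$, or is zero, or is a distant tail of some $v^i$. Using \eqref{ptwise}, $\|\sfl^2\|_{H^1(K)}\lesssim\int_K\fd$, and $\|\sfl^2\|_{L^2(K)}^2\lesssim\int_K\fd$, we get
\[
\Bigl|\int_K\omega\sfl^3\Bigr|\lesssim(\theta+o(1))\int_K\omega\fd .
\]
So $\int_K\omega_n\mathfrak g_n\le0$. Altogether $\int_0^T\int\omega_n\mathfrak g_n\le0$ for large $n$, which is a contradiction.
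\end{proof}

The second lemma says that the remainder does not linger at a solitary wave. Let
\[
\mathcal B_\gamma=\sum_j\int_I\int e^{-\gamma|X-X_j|}\fd\,dX\,d\tau .
\]

\begin{lemma}\label{L:RAGE}
For each $\nu_1>0$ there is $C'$ such that for all sufficiently small $\gamma$ and $\delta$,
\[
\int_I\cN^2\le\nu_1\mathcal B_\gamma+C'\Bigl(1+\int_I\cI^2\Bigr).
\]
\end{lemma}

\begin{proof}
As $\cN\lesssim1$, it suffices to exclude, for each $j$, a bad sequence with $X_j(0)=0$ and
\begin{equation}\label{bad2}
\int_0^T\cN_j^2>\nu_1\int_0^T\!\!\int e^{-|X-X_j|/n}\fd+n\int_0^T\cI^2\quad\text{for }1\le T\le n .
\end{equation}
In the limit, $\int_0^T\int e^{-a|X-X_j|}v_\infty^2\ge\nu_1\int_0^T\|v_\infty\|_{H^1}^2$. This rules out type (2) in Lemma~\ref{L:tri}. It also rules out type (3), because the left side divided by $T$ would tend to zero. Thus $v_\infty\equiv0$, and $q_\infty$ is the soliton $Q_{b_j}(X-4b_j^2\tau)$.

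Fix a large $T$ and let $A_n^2=\int_0^T\cN_j^2$, which is positive and tends to zero. For large $n$, the orthogonality conditions hold on $[0,T]$. By \eqref{bad2}, $\sfl_n/A_n$ converges weakly, locally, to some $\phi\in L^2H^1$ with $\nu_1\int_0^T\|\phi\|^2\le1$. Moreover, $\cI/A_n\to0$ in $L^2(0,T)$, and $\lambda_j/A_n$ is bounded there.

Apply Lemma~\ref{L:rho} to the single wave $j$ and divide by $A_n$. On compact sets, the other waves contribute $O(\cI/A_n)$, while $\fa/A_n\to0$ in $L^2$ and $\fe/A_n\to0$ in $L^1$. So $\phi$ satisfies the hypotheses of Lemma~\ref{L:lin} in the variable $Y=X-4b_j^2\tau$.

The same equation bounds $(\rho-\rho^j)_\tau/A_n$ in $L^1H^{-4}_{\rm loc}$, and $(\rho-\rho^j-\sfl)/A_n\to0$ in $L^2H^{-2}_{\rm loc}$. By the Aubin--Lions lemma and the bound in $L^2H^1_{\rm loc}$, the convergence of $\sfl_n/A_n$ is strong in $L^2_{\rm loc}$. The tails of $\cN_j^2$ are controlled by \eqref{bad2}. Hence $\int_0^T\int e^{-a|Y|}\phi^2=1$. For $T\gg1/\nu_1$, this contradicts Lemma~\ref{L:lin}.
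\end{proof}

The rate at which the $j$th wave feeds the remainder is
\[
\cP_j=\int\bigl(6Q_j'v^2-2\sff_jv\bigr)\,dX .
\]
The third lemma shows that this is almost a time derivative. The reason is that \eqref{KdV} conserves the energy $\frac{16}3\beta^3$ attached to an eigenvalue.

\begin{lemma}\label{L:exchange}
Let $\delta$ be small and $R$ large. If $\mu$ and $1/\Delta$ are small enough in terms of $R$, then there are Lipschitz functions $\cL_j(\tau)=O(1)$ with
\[
|\dot\cL_j+\cP_j|\lesssim R^{-1}\cM^2+C_R\cI^2,\qquad|\cL_j|\lesssim\cN^2+R^{-1}\cM^2+C_R\cI^2 .
\]
Along any sequence for which $R\to\infty$ and the spreads tend to zero,
\begin{equation}\label{L lim}
\cL_j-2\langle Q_j,q\rangle+\|Q_j\|^2+\tfrac{16}3\beta_j^3\to0 .
\end{equation}
\end{lemma}

\begin{proof}
Use the variable $Y=X-X_j$, and write $Q=Q_{\sigma_j}$. Let $P$ denote multiplication by a cutoff $\theta(Y/R)$, followed by mollification at scale $1/R$. Put $\sfu=P(\rho-\rho^j)$, $\hat\beta=\beta_1(Q+\sfu)$, and
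\[
\cL_j=\|Q\|^2+2\langle Q,\sfu\rangle-\tfrac{16}3\hat\beta^3 .
\]
We require $\Delta\ge R^2$, and take $\mu$ so small that $\|Q+\sfu-Pq\|\lesssim1/R$.

Consider a sequence as in \eqref{L lim}. At $Y=0$, the functions $Pq$ and $q$ have the same weak limit. Every other non-zero profile of $Pq$ has the form $cg$, where $0<c\le1$ and $g$ is a profile of $q$ located far from all the $y_k$. For these, ($*$) gives $\beta_1(cg)\le\beta_1(g)\le b_*$. By Lemma~\ref{L:prof}, $\hat\beta-\beta_j\to0$, $\limsup\beta_2(Q+\sfu)\le b_*$, and the ground state $\psi$ of $Q+\sfu$ remains near the origin. This proves \eqref{L lim}. Arguing by contradiction, it also shows that for $\delta$ small and $R$ large, Lemma~\ref{L:ground} applies uniformly and gives $\psi\lesssim e^{-4a|Y|}$.

Let $\psi_0$ be the ground state for $Q$, and let $U=\|e^{-2a|Y|}\sfu\|$. We have $\langle\psi,\psi_0\rangle\gtrsim1$ and
\[
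(-\partial^2+Q+\sigma_j^2)\psi=(\sigma_j^2-\hat\beta^2-\sfu)\psi .
\]
Pair this with $\psi_0$, and then apply the reduced resolvent of the operator on the left. We obtain $\|\cosh(2aY)(\psi-\psi_0)\|_{H^2}\lesssim U$ and $\sigma_j^2-\hat\beta^2=\langle\sfu,\psi_0^2\rangle+O(U^2)$. Since $Q=-4\sigma_j\psi_0^2$, it follows that
\begin{equation}\label{grad}
|\cL_j|\lesssim U^2\quad\text{and}\quad\|\cosh(2aY)\,\mathsf g\|_{H^2}\lesssim U,\quad\text{where }\mathsf g=2Q+8\hat\beta\psi^2 .
\end{equation}

Let $V=\dot X_j-\mathsf c(\sigma_j)+4\sigma_j^2$, and define $\mathrm{Err}$ by
\[
\sfu_\tau=V\sfu'-\sfu'''+(6Q\sfu+3\sfu^2)'-\sff_j+\mathrm{Err}.
\]
Then $Q+\sfu$ solves \eqref{KdV} in a moving frame, with forcing $\mathrm{Err}$. Without the forcing, $\|\sfu\|^2+\cL_j=\|Q+\sfu\|^2-\frac{16}3\hat\beta^3$ would be conserved. Subtracting the derivative of $\|\sfu\|^2$, we find
\begin{equation}\label{L dot}
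\dot\cL_j+\int\bigl(6Q'\sfu^2-2\sff_j\sfu\bigr)=\langle\mathsf g,\mathrm{Err}\rangle .
\end{equation}
Apply Lemma~\ref{L:rho} to the single wave $j$, and use \eqref{ptwise}. Up to errors of size $C_R(o(1)\cM+\cI)$ in $H^3$, we have $\sfu=P\sfl$ and
\[
\mathrm{Err}=[P,V\partial-\partial^3]\sfl+P(6Q\sfl+3\sfl^2)'-\bigl(6QP\sfl+3(P\sfl)^2\bigr)'+(1-P)\sff_j .
\]
The commutator has order two, with coefficients $O(1/R)$. The operator $1-P$ gains a factor $1/R$ at the cost of one derivative and part of the exponential weight. Moreover $\|\sfl\|\lesssim1$, so that $\|e^{-a|Y|/2}\sfl^2\|\lesssim\cM$. For small $\mu$, we therefore have
\[
\|\sech(2aY)\mathrm{Err}\|_{H^{-2}}+\|e^{-2a|Y|}(\sfu-v)\|\lesssim R^{-1}\cM+C_R\cI .
\]
The lemma now follows from \eqref{grad} and \eqref{L dot}.
\end{proof}

Waves in the same cluster have nearly equal speeds, so their separation is not controlled by Lemma~\ref{L:Z}. However, they repel each other, as in \cite{Miz}. To see this, let $\Lambda\subset\{1,\dots,N\}$. Let $\cE^\Lambda=\frac94\mu^{-3}E_\chi$, computed with $\chi\equiv1$ and with the comparison state containing only the waves in $\Lambda$. Then $\cE^\Lambda=O(1)$.

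For this smaller state, $v$ is increased by $\sum_{k\notin\Lambda}(Q_k+o(1)s_k)$. The function $\sqrt\fe$ changes by $O(\sum_{k\notin\Lambda}s_k)$, and $\fa$ by $o(1)\sum_{k\notin\Lambda}s_k$. Lemma~\ref{L:energy} and \eqref{overlap} thus give
\begin{equation}\label{sub}
\dot\cE^\Lambda=\sum_{j\in\Lambda}\cP_j+\sum_{\substack{j\in\Lambda,\ k\notin\Lambda\\b_j=b_k}}F_{jk}+O\bigl(o(1)\cM^2+\cI\cN+\cI^2\bigr),
\end{equation}
where $F_{jk}=\int(6Q_j'Q_k^2+o(1)s_js_k^2)$. This integral is dominated by a neighbourhood of $X_k$, where $Q_j'$ has a fixed sign. So for large $\Delta$,
\[
\sgn(X_k-X_j)F_{jk}\sim e^{-2\sigma_j|X_j-X_k|}.
\]

\begin{lemma}[Repulsion]\label{L:rep}
For $j\ne k$ with $b_j=b_k$, we have
\[
\int_Ie^{-2\sigma_j|X_j-X_k|}\lesssim1+\int_I\cM^2.
\]
Moreover, $\int_I\cI^2\lesssim e^{-a\Delta}\bigl(1+\int_I\cM^2\bigr)$.
\end{lemma}

\begin{proof}
Let $\Lambda$ consist of $j$ and those members of its cluster that lie on the opposite side of $X_j$ from $X_k$. All the forces in \eqref{sub} then have the same sign. Hence
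\[
\int_Ie^{-2\sigma_j|X_j-X_k|}\lesssim1+\int_I(\cM^2+\cI^2).
\]
The terms of $\cI^2$ coming from a single cluster are at most $e^{-a\Delta}$ times these integrands. By Lemma~\ref{L:Z}, the terms coming from different clusters have integral $O(e^{-a\Delta})$. As $\Delta$ is large, both claims follow.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:key}]
Let $\gamma\le a$, so that $\int_I\cM^2\le\mathcal B_\gamma$. Take $Z=Z_j$ in \eqref{weight}. Since $\omega\le\gamma$, formula \eqref{Src} and Lemma~\ref{L:mod}(iv) give
\[
\cR_\chi=\sum_k\chi(X_k)\cP_k+O\bigl(\gamma\cN^2+o(1)\cM^2+\cI\cN+\cI^2\bigr).
\]
Replace $\cP_k$ by $-\dot\cL_k$ and integrate by parts in time, noting that $\frac d{d\tau}\chi(X_k)=O(\gamma)$. Applying Lemma~\ref{L:mono} and summing over $j$, we obtain
\[
\gamma\mathcal B_\gamma\le C\Bigl(1+\gamma\int_I\cN^2+R^{-1}\mathcal B_\gamma\Bigr)+C_R\int_I\cI^2,
\]
where $C$ is independent of $\gamma$ and $R$. First choose $\nu_1=1/(4C)$ in Lemma~\ref{L:RAGE}, and fix $\gamma$ accordingly. Next choose $R\ge4C/\gamma$. Finally, take $\delta$ so small that Lemma~\ref{L:exchange} applies and that Lemma~\ref{L:rep} allows us to absorb the terms containing $\cI$. This gives $\mathcal B_\gamma\lesssim1$, and the proposition follows.
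\end{proof}

\section{Soliton resolution}\label{S:res}

We can now prove the two theorems.

\begin{proof}[Proof of Theorem~\ref{T:spec}]
Suppose that $\mu_n\to0$ and that some $\beta_j$ oscillates by at least $\eps$ on a compact interval $I_n$. By \eqref{Darboux}, $\beta_j\lesssim j^{-1/3}$, so we may take $j$ fixed. The functions $\beta_k(\tau)$ are continuous. By a \emph{refinement} we mean passage to a subsequence and to subintervals.

We first arrange a spectral gap. Say that $k$ \emph{moves} if the oscillation of $\beta_k$ on $I_n$ is bounded below and $\liminf_n\inf_{I_n}\beta_k>\eps/4$. Some index moves in some refinement. Choose a refinement in which the largest possible index $N$ moves. The oscillation of $\max\{\beta_{N+1},\eps/4\}$ then tends to zero, while that of $\beta_N$ does not. After a further refinement, in which $N$ still moves, there is therefore $b_*>0$ with $\beta_{N+1}\le b_*$ and $\beta_N-b_*$ bounded below.

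Next we arrange that the spreads vanish. Consider the refinements in which the oscillation of $\vec\beta=(\beta_1,\dots,\beta_N)$ is bounded below. Choose one in which as many as possible of the gaps $\beta_k-\beta_{k+1}$, $k<N$, are bounded below. Every other gap tends uniformly to zero. Otherwise it would reach some value $2g>0$ along a subsequence. It would then either stay above $g$, or pass between $2g$ and $g$ on a subinterval where it is at least $g$. Both alternatives contradict maximality.

Let $\vec b$ be the limit of $\vec\beta$ at the left endpoints. Choose $V_0,V_1$ as in \eqref{fixed}, and fix $\delta$ as in Section~\ref{S:decay}. Shorten $I_n$ so that it is $\delta$-admissible, keeping the oscillation of $\vec\beta$ bounded below. The spreads of the clusters of $\vec b$ tend uniformly to zero.

Now we remove the collisions. By Lemma~\ref{L:Z}, the times at which $|y_j-y_k|\le L$ for some pair with $b_j\ne b_k$ lie in at most $N^2$ intervals of length $O(L)$. If $L=L_n\to\infty$ slowly, then by \eqref{short} the oscillation of $\vec\beta$ on these intervals tends to zero. So we may replace $I_n$ by one of the complementary intervals. Then $I_n$ is $\delta$-separated, and $\Delta_n\to\infty$ by ($*$).

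Proposition~\ref{P:key} and Lemma~\ref{L:rep} give $\int_{I_n}\cM^2\lesssim1$ and $\int_{I_n}\cI^2\to0$. Let $\Lambda$ be a whole cluster, so that \eqref{sub} contains no forces. Apply Lemma~\ref{L:exchange} with $R_n\to\infty$ slowly. We find that the oscillation of $\cE^\Lambda+\sum_{j\in\Lambda}\cL_j$ on $I_n$ tends to zero. On the other hand, expanding the square shows that
\[
\cE^\Lambda-\tfrac94\mu^{-3}E+\sum_{j\in\Lambda}\bigl(2\langle Q_j,q\rangle-\|Q_j\|^2\bigr)\to0
\]
uniformly on $I_n$. By \eqref{L lim} and the conservation of $E$, the oscillation of $\sum_{j\in\Lambda}\beta_j^3$ tends to zero. Since the spreads vanish, so does the oscillation of $\vec\beta$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:res}]
It suffices to show that in any sequence of solutions with $\mu_n\to0$, some member satisfies the conclusion. We may assume that $\beta_j(q_n(0))\to b_j$ for every $j$. Choose $b_*\in(0,\eps)$ distinct from all the $b_j$, with $4b_*^2<6\eps$. Let $N$ be the number of $b_j>b_*$. Choose $V_0,V_1$ as in \eqref{fixed} with $V_1<6\eps$, and let $\delta$ be small.

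By Theorem~\ref{T:spec}, the interval $[0,\infty)$ is $\delta$-admissible for large $n$. Fix such an $n$. By Lemma~\ref{L:Z}, some $[T,\infty)$ is $\delta$-separated. Proposition~\ref{P:key} then gives $\int_T^\infty(\cM^2+\cI^2)<\infty$. As $\cI$ is Lipschitz, $\cI\to0$; that is, $|X_j-X_k|\to\infty$.

Apply Lemma~\ref{L:mono} with $Z=X_0+V_0\tau$. Since $|\cR_\chi|\lesssim\cM^2+\cI^2$,
\[
\limsup_{\tau\to\infty}\int_{X>V_1\tau}\fe\lesssim\cE_\chi(\tau_0)+\int_{\tau_0}^\infty(\cM^2+\cI^2).
\]
Sending $X_0\to\infty$ and then $\tau_0\to\infty$, we obtain
\begin{equation}\label{conv}
\int_{X>V_1\tau}\fe\,dX\to0 .
\end{equation}
In particular $\cN\to0$, because $\dot Z_j\ge V_1+\nu_0$.

It remains to show that $\sigma_j(\tau)$ converges. By \eqref{sub} and Lemma~\ref{L:rep}, $\dot\cE^{\{j\}}$ is integrable, so $\cE^{\{j\}}$ has a limit. Expanding its definition about the wave $j$ gives
\[
\cE^{\{j\}}=\tfrac94\mu^{-3}\bigl[E-E(W_{\mu\sigma_j})\bigr]+O(\cN+\cI).
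\]
As $E(W_\kappa)$ is strictly increasing in $\kappa$, it follows that $\sigma_j(\tau)$ converges to some $\sigma_j^+$. By Lemma~\ref{L:mod}(iv), $\dot X_j\to\mathsf c(\sigma_j^+)$, and this speed exceeds $V_1$. By parts (i) and (iii) of the same lemma, $|\sigma_j^+-\beta_j(0)|\le\eps$ if $\delta$ was chosen small enough. The theorem follows from \eqref{conv}, with $\kappa_j^+=\mu\sigma_j^+$, $\xi_j=t+X_j/\mu$, and $c_*=1+\frac16\mu^2V_1$.
\end{proof}

\section{Orbital stability}\label{S:orb}

With Theorem~\ref{T:spec} in hand, the corollary follows by the variational scheme of \cite{KV}. We use the molecular decomposition \cite[Proposition~3.1]{KV}. It states that a finite sum of multisolitons, with disjoint sets of eigenvalues and mutually diverging translations, approaches in $L^2$ the manifold of multisolitons having the combined set of eigenvalues.

\begin{proof}[Proof of Corollary~\ref{C:orb}]
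Order the $b_j$ decreasingly, and let $\mathsf m=\frac{16}3\sum b_j^3=\|Q_{\vec b,\vec c}\|^2$. Expanding the square,
\begin{equation}\label{dist}
\tfrac98\dist(t)^2=\tfrac94\mu^{-3}E+\mathsf m-2\sup_{\vec c}\langle q,Q_{\vec b,\vec c}\rangle+o(1).
\end{equation}
Take solutions with $\mu_n\to0$ and $\dist(0)\to0$, and arbitrary times $t_n$. We must show that $\dist(t_n)\to0$ along a subsequence. Let $g_n$ be the function $q$ at time $t_n$.

The assumption on the data gives $\frac94\mu_n^{-3}E\to\mathsf m$ and $\beta_j(q_n(0))\to b_j$. By \eqref{q bound} and Theorem~\ref{T:spec}, $\limsup\|g_n\|^2\le\mathsf m$ and $\beta_j(g_n)\to b_j$. Lemma~\ref{L:prof} distributes the $b_j$ among profiles $g^i$, and \eqref{Darboux} gives $\sum\|g^i\|^2\ge\mathsf m$. Equality must hold, so $g_n-\sum g^i(\cdot-x_n^i)\to0$ in $L^2$.

Equality also means that removing its finitely many eigenvalues reduces each $g^i$ to zero. Hence each non-zero $g^i$ is a multisoliton \cite{DT}. By the molecular decomposition, $\inf_{\vec c}\|g_n-Q_{\vec b,\vec c}\|\to0$. Now \eqref{dist} shows that $\dist(t_n)\to0$.
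\end{proof}

\end{document}
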